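\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amssymb,enumerate,microtype,hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NP}{\mathrm{NP}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cong}{Cong}
\DeclareMathOperator{\Pow}{Pow}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Pol}{Pol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

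\begin{document}

\title{NP and rational points of polynomial height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field.
We prove that a subset of $K^n$ is in NP if and only if it is the set of parameters for which some fixed polynomial equation has a solution in $K$, with the height of the smallest solution bounded by a polynomial in the height of the parameters.
This is the analogue, for rational points over $K$, of the Adleman--Manders conjecture.
Along the way, we show that $\F_q[t]$ has a diophantine definition in $\F_q(t)$ with witnesses of polynomial degree.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

Let $K$ be a global function field of characteristic $p$, with constant field $\F_q$.
The \defi{height} $h(x)$ of $x \in K$ is the degree of its divisor of poles, and the height of a tuple is the largest height of an entry.
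\begin{itemize}
\item Call $A \subset K^n$ \defi{diophantine} if there is a polynomial $f$ over $K$ in $n+m$ variables such that
\[
	A = \{a \in K^n : f(a,x)=0 \textup{ for some } x \in K^m\}.
\]
\item Call $A$ \defi{efficiently diophantine} if $f$ and a constant $c$ can be chosen so that, in addition, each $a \in A$ has a solution $x$ with $h(x) \le (h(a)+2)^c$.
\end{itemize}
Thus the equation has a small solution when $a \in A$, and no solution of any height when $a \notin A$.
The purpose of this article is to determine the efficiently diophantine sets.

\begin{remark}
\label{R:formulas}
Bhatt and Poonen compare several definitions of diophantine set; over $K$ these all agree \cite[Corollary~1.5]{BP}.
The usual conversion of an existential formula to one equation introduces only inverses of polynomial expressions as new unknowns, so it respects polynomial height bounds.
Hence we may use arbitrary existential formulas in the second definition too.
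\end{remark}

\begin{remark}
\label{R:encoding}
To encode $x \in K$ as a string, fix a nonconstant $t$ and a basis of $K$ over $\F_q(t)$, and list the coefficients of the numerators and denominators of the coordinates of $x$.
The length is within a constant factor of $h(x)+1$; see Lemma~\ref{L:coordinates}.
Arithmetic, and conversion between two such encodings, take polynomial time.
So it makes sense to say that a subset of $K^n$ is in $\NP$.
\end{remark}

\begin{theorem}
\label{T:main}
Let $K$ be a global function field. \hfill
\begin{enumerate}[\upshape (a)]
\item \label{I:NP}
A subset of $K^n$ is efficiently diophantine if and only if it is in $\NP$.
\item \label{I:time}
Suppose that a nondeterministic Turing machine accepts $A \subset K^n$, and let $\tau(a)$ be the length of its shortest accepting computation on $a \in A$.
Then there exist $f$ and $c$ such that $f(a,x)=0$ is solvable in $K$ exactly when $a \in A$, and in that case
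\[
	\tau(a) \le \min\{h(x) : f(a,x)=0\} \le (\tau(a)+h(a)+2)^c.
\]
\end{enumerate}
\end{theorem}

By the theorem of Davis, Putnam, Robinson, and Matiyasevich (DPRM), the diophantine subsets of $\Z^n$ are the computably enumerable ones \cite{Matiyasevich}.
Adleman and Manders \cite{AM} proposed the quantitative refinement that solutions of polynomial length should suffice for every set in $\NP$.
Part~\eqref{I:NP} is this statement with $K$ in place of $\Z$.

Hilbert's tenth problem over global function fields was settled by Pheidas, Videla, Shlapentokh, and Eisentr\"ager \cite{Pheidas,Videla,Shlapentokh,Eisentraeger}, and Demeyer proved DPRM for $\F_q[t]$ \cite{Demeyer}.
For global \emph{fields}, DPRM is very recent: see \cite{BB} for $\Q$, and the work of Pasten and Vidaux \cite{PV} and of Fehm \cite{Fehm} for function fields.
Part~\eqref{I:time} contains DPRM for $K$, by a proof independent of these results, and determines the size of the solutions up to a polynomial.
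To our knowledge, a polynomial bound is new even for the subset $\F_q[t]$ of $\F_q(t)$.

That subset is in fact the hard case.
One must bound the height of an unknown $x \in K$ by diophantine means.
The polynomials $t^{q^k}-t$ are easy to define, but the least one divisible by a typical polynomial of degree $n$ has degree at least exponential in $n$.
In Section~\ref{S:heights}, we instead express $x$ through boundedly many polynomials whose irreducible factors have logarithmic degree, and certify these by descent on a Jacobian of large rank.
In Section~\ref{S:polynomials}, fixed points of the Cartier operator convert the height bound into integrality.
Section~\ref{S:machines} simulates Turing machines.
We do not optimize the exponents, and we prove nothing about $\Z$ or number fields.

\begin{corollary}
\label{C:consequences}
Let $K$ be a global function field. \hfill
\begin{enumerate}[\upshape (a)]
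\item There is a single polynomial $f(a,x)$ for which deciding solvability in $K$, given $a \in K$, is $\NP$-complete.
\item The efficiently diophantine sets are closed under complement if and only if $\NP=\mathrm{coNP}$.
\item For any nonempty finite set $S$ of places, Theorem~\ref{T:main}\eqref{I:NP} holds with the ring of $S$-integers $\OO_S$ in place of $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a) and (b), encode binary strings as monic polynomials with coefficients in $\{0,1\}$, and apply Theorem~\ref{T:main}.

(c) Choose $t$ whose set of poles is $S$.
Each $x \in K$ is $a/b$ with $a \in \OO_S$ and $b \in \F_q[t]$, both of height $O(h(x))$.
So it suffices to impose $b \ne 0$ efficiently.
Following \cite{DL}, use the equation $by=(tu-1)((t+1)v-1)$.
Over $\OO_S$ it implies $b \ne 0$, since $t$ and $t+1$ are nonunits.
If $b \in \F_q[t]-\{0\}$, write $b=b_1b_2$ with $b_1$ prime to $t$ and $b_2$ prime to $t+1$; inverting $t$ modulo $b_1$ and $t+1$ modulo $b_2$ gives a solution of degree $O(\deg b+1)$.
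\end{proof}

\section{Defining Frobenius powers and congruences}
\label{S:tools}

In this section and the next, $t$ is any element of $K-K^p$, and $F=\F_q(t)$; the case $K=F$ is allowed.
Let $C$ be the smooth projective curve with function field $K$, and let $g$ be its genus.
Constants may depend on $K$ and $t$.
A \defi{formula} is an existential formula with parameters in $K$, and its \defi{witnesses} are the values of the quantified variables.

The ideas in this section are known.
We give proofs because we need bounds on the witnesses.

\begin{lemma}
\label{L:coordinates}
Let $L/F$ be a finite extension with basis $b_1,\ldots,b_m$, and let $z \in L$.
Suppose that the pole divisors of $z,b_1,\ldots,b_m$ have degree at most $H$ over $\F_q$.
Then each coordinate of $z$ is a quotient of polynomials of degree at most $(m+1)H$.
\end{lemma}

\begin{proof}
Let $N=(m+1)H$.
For $a_i \in \F_q[t]$ of degree at most $N$, the elements $a_0z+\sum_{i \ge 1} a_ib_i$ lie in the Riemann--Roch space of one effective divisor of degree at most $(m+1)N$.
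Its dimension over $\F_q$ is at most $(m+1)N+m < (m+1)(N+1)$.
So there is a nontrivial relation, and it has $a_0 \ne 0$.
\end{proof}

\begin{lemma}[cf.~\cite{Pheidas,Shlapentokh,Eisentraeger}]
\label{L:Frobenius}
The set of triples $(t^Q,x,x^Q)$, where $x \in K$ and $Q \in \{1,p,p^2,\ldots\}$, is defined by a formula with witnesses of height $O(Q(h(x)+1))$.
\end{lemma}

\begin{proof}
Let $\rho=2g+2$, and fix a squarefree $G \in \F_p[X]$ of degree $3\rho+3$.
Write $u \approx u'$ if $G(u)G(u') \ne 0$ and both
\begin{equation}
\label{E:AS}
	\frac{1}{G(u)}-\frac{1}{G(u')} \qquad\textup{and}\qquad \frac{u}{G(u)}-\frac{u'}{G(u')}
\end{equation}
lie in $\{y^p-y : y \in K\}$.
We claim that for $u \notin K^p$, this holds if and only if $u'=u^{p^k}$ for some $k \ge 0$.
If $u'=u^{p^k}$, telescoping sums provide witnesses of height $O(h(u'))$.

Conversely, suppose that $u \approx u'$.
By Riemann--Hurwitz, the ramification indices $e_z$ of $u$ at the points $z \in C(\Fbar_q)$ satisfy $\sum(e_z-1) \le \rho h(u)$.
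So $G(u)$ has at least $(\rho+3)h(u)$ simple zeros.
A function $y^p-y$ has no simple pole, so $u'$ is nonconstant.
Taking $p$th roots of $u'$ preserves $u \approx u'$, so we may assume that $u' \notin K^p$, and by symmetry that $h(u') \le h(u)$.
At least $3h(u)$ of the simple zeros of $G(u)$ are unramified for $u'$.
At each of these, the functions \eqref{E:AS} have at most a simple pole, hence are regular, and this forces $u-u'$ to vanish.
Since $h(u-u') \le 2h(u)$, we get $u=u'$, proving the claim.

Given $(T,x,y)$, let $u=x^p+t^{p+1}$ and $u'=y^p+T^{p+1}$, and require that $t \approx T$, $u \approx u'$, and $u+t \approx u'+T$.
These hold for the triples in the statement.
Conversely, none of $t,u,u+t$ lies in $K^p$, so the conditions give $T=t^Q$, $u'=u^{Q_1}$, and $t^Q+u^{Q_1}=(t+u)^{Q_2}$ for some powers $Q,Q_1,Q_2$ of $p$.
The least of the three exponents must occur twice, and then the equation shows that all three are equal.
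Thus $y=x^Q$.
\end{proof}

From now on, formulas may contain variables $Q,R,\ldots$ ranging over the powers of $p$; the variable $Q$ stands for the element $t^Q$.
By Lemma~\ref{L:Frobenius}, we may use the expressions $x^Q$ and $QR$.
Hence we may also say that $R \le Q$, or that $\log_p Q$ lies in a fixed residue class.

Fix $\kappa \in \F_q$ such that $X^2-X+\kappa$ is irreducible, and let $\theta$ be a root.
For $N \in K^\times$, let $\mathcal{A}_N=K(\theta) \oplus K(\theta)j$ be the quaternion algebra with $j^2=N$ and $j\theta=(1-\theta)j$.
Let $\Int(N,z)$ be the formula saying that $N(1+Nz^2) \ne 0$ and that some $\alpha \in \mathcal{A}_N$ has
\[
	\Trd \alpha = 1 \qquad\textup{and}\qquad \Nrd \alpha = \frac{\kappa}{1+Nz^2}.
\]

\begin{lemma}[cf.~\cite{Rumely,Poonen}]
\label{L:Int}
\hfill
\begin{enumerate}[\upshape (a)]
\item If $\Int(N,z)$ holds, then $w(z) \ge 0$ for each place $w$ of $K$ of odd degree with $w(N)=1$.
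\item Let $N \in F^\times$ and $z \in F$.
Let $\Sigma$ be the set of places $v$ of $F$ for which $\deg v$ and $v(N)$ are odd.
Suppose that $\Sigma \ne \emptyset$, and that $v(N)=1$ and $v(z) \ge 0$ for all $v \in \Sigma$.
Then $\Int(N,z)$ holds with witnesses of height $O(h(N)+h(z))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu=\kappa/(1+Nz^2)$.

(a) The algebra $\mathcal{A}_N \otimes K_w$ is a division algebra.
If $w(z)<0$, then $w(\nu)>0$, so the characteristic polynomial $X^2-X+\nu$ of $\alpha$ has two distinct roots in $K_w$.
This is impossible.

(b) Work with the algebra $\mathcal{A}_N$ over $F$; it is ramified exactly at $\Sigma$.
For $v \in \Sigma$, the polynomial $X^2-X+\nu$ is irreducible modulo $v$.
By the local-global principle, the quadratic field that it defines embeds in $\mathcal{A}_N$.
So the quaternary form $\varphi=\Nrd-\nu\Trd^2$ is isotropic.
Every nontrivial zero has nonzero trace, since $\mathcal{A}_N$ is a division algebra, and can be scaled to give $\alpha$.

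It remains to find a small zero, which we do by the method of Cassels \cite{Cassels}; see also \cite{Prestel}.
Scale $\varphi$ so that its coefficients are polynomials of degree at most $H=O(h(N)+h(z))$, and let $\beta$ be its polar form.
Let $a \in \F_q[t]^4$ be a nontrivial zero of least degree $e$; say $\deg a_1=e>0$.
Linear algebra gives a nonzero $b_1 \in \F_q[t]$ of degree less than $e$ such that the fractional parts of $b_1a_i/a_1$ for $i=2,3,4$ have degree at most $-e/3$.
Let $b$ be the polynomial part of the vector $(b_1/a_1)a$.
By minimality, $\varphi(b) \ne 0$.
Hence $a^*=\varphi(b)a-\beta(a,b)b$ is another nontrivial polynomial zero.
Replacing $b$ by $b-(b_1/a_1)a$ does not change $a^*$, so $e \le \deg a^* \le H+e-2e/3$.
Thus $e \le 3H/2$.
\end{proof}

We use Lemma~\ref{L:Int} only through the following two special cases.
Suppose that $Q$ is an odd power of $q$.
Let $M=t^{Q-1}-1$, and let $N$ be whichever of $M$ and $tM$ has even degree.
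Then $N$ is squarefree, and its irreducible factors have odd degree.
Define $\Cong(Q,x)$ to be $\Int(N,x/M)$.

\begin{corollary}
\label{C:Cong}
\hfill
\begin{enumerate}[\upshape (a)]
\item \label{I:Cong}
If $\Cong(Q,x)$ holds, then $x$ vanishes at every place of $K$ of odd degree that is a simple zero of $t^{Q-1}-1$.
If $x \in (t^{Q-1}-1)\F_q[t]$, then $\Cong(Q,x)$ holds with witnesses of height $O(Q+h(x))$.
\item \label{I:degree}
Suppose that $K=F$.
For $f \in \F_q[t]$ and $R$ a power of $p$, the condition $\deg f<R$ is expressed by a formula with witnesses of height $O(R)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is immediate.
For (b), let $\gamma=t^2-t+\kappa$ and use $\Int(t/\gamma,\, tf^2/\gamma^R)$, for which $\Sigma=\{0,\infty\}$.
\end{proof}

\section{Bounding heights}
\label{S:heights}

\begin{theorem}
\label{T:height}
There exist a formula $\Ht(x,Q)$ and constants $c_1,c_2 \ge 1$ with the following properties.
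\begin{enumerate}[\upshape (a)]
\item If $\Ht(x,Q)$ holds, then $h(x) \le c_1Q$.
\item If $x \in F$ and $Q \ge (h(x)+2)^{c_2}$, then $\Ht(x,Q)$ holds with witnesses of height $O(Q^3)$.
\end{enumerate}
\end{theorem}

Fix an integer $r \ge 24$ such that $r-1$ is a power of $p$.
Call $Q$ \defi{admissible} if it is an odd power of $r-1$.
In the next three lemmas, $Q$ is admissible and $d=Q+1$, so $r \mid d$.
Let
\[
	\Phi(x)=x^{r-1}(x+1)(x+t^d).
\]
For each $\zeta \in \mu_d(\Fbar_q)$, the curve $y^r=\Phi(x)$ contains the point
\[
	P_\zeta=\bigl(\zeta t,\; \zeta t(1+\zeta t)^{d/r}\bigr).
\]
These points were found by Ulmer for $r=2$ \cite{Ulmer}, and were studied for general $r$ in \cite{Berger}, together with the descent map $x+1$ that we now use.

Let $\Pow(u,Q)$ say that there exist commuting $r^2 \times r^2$ matrices $X,Y$ over $K$, elements $z \in K^\times$ and $\epsilon \in \F_q^\times$, and integers $0 \le i,j<r$ such that
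\begin{equation}
\label{E:Pow}
	Y^r=\Phi(X) \qquad\textup{and}\qquad u \det(X+1)=\epsilon\, t^i(t^d-1)^j z^r.
\end{equation}
Since $r$ is fixed, this is a formula.

\begin{lemma}
\label{L:Pow}
\hfill
\begin{enumerate}[\upshape (a)]
\item If $\Pow(u,Q)$ holds, then $u \ne 0$, and $r \mid w(u)$ for every place $w$ of $K$ that is not a zero or pole of $t(t^d-1)$.
\item Let $Z \subset \mu_d(\Fbar_q)$ be Galois-stable, and let $u=\pm t^k\prod_{\zeta \in Z}(1+\zeta t)$ with $|k| \le d$.
Then $\Pow(u,Q)$ holds with witnesses of height $O(d^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Taking a composition series of $K^{r^2}$ as a $K[X,Y]$-module, we write $\det(X+1)$ as a product of norms $\operatorname{N}_{L/K}(x+1)$, where $L=K(x,y)$ is a finite extension, $y^r=\Phi(x)$, and $x \ne -1$.
Let $v$ be a normalized valuation of $L$ above $w$.
If $v(x+1)>0$, then $rv(y)=v(x+1)$.
If $v(x+1)<0$, then $rv(y)=(r+1)v(x+1)$.
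So $r \mid v(x+1)$ in all cases.
Hence $r \mid w(\det(X+1))$, and \eqref{E:Pow} gives the result.

(b) Let $n=\#Z$.
Let $\mathcal{X}$ be the regular projective model of $y^r=\Phi(x)$ over $F$.
The map $x$ is totally ramified above $\infty$ and $-1$, at rational points $P_\infty$ and $P_*$.
The monomials $x^iy^j$ with $j<r$ have distinct pole orders $ri+(r+1)j$ at $P_\infty$, and every integer $\ge r^2$ is such an order.
Choose a nonzero combination $\phi$ of the $n+1$ monomials of orders $r^2,\ldots,r^2+n$ that vanishes at $P_\zeta$ for all $\zeta \in Z$.
This is a Galois-stable system of $n \le d$ linear equations with coefficients in $\Fbar_q[t]$ of degree $O(d^2)$.
By Cramer's rule and Galois descent, we may take the coefficients of $\phi$ in $\F_q[t]$, of degree $O(d^3)$.

The divisor of zeros of $\phi$ is $\sum_{\zeta \in Z} P_\zeta+eP_*+D$, where $D$ is effective, avoids $P_*$, and has degree at most $r^2$.
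Let $V$ be the direct sum of the residue fields of the points of $D$, repeated according to multiplicity.
Let $X$ and $Y$ be multiplication by $x$ and $y$ on $V$.
If $b$ is the coefficient of the highest monomial in $\phi$, then the norm of $\phi$ to $F[x]$ is
\[
	\psi(x)=\pm b^r (x+1)^e \det(x-X) \prod_{\zeta \in Z}(x-\zeta t).
\]
At $P_*$, the function $y$ is a uniformizer, with norm $\pm\Phi(x)$, and $\Phi'(-1)=\pm(t^d-1)$.
So the value of $\psi(x)/(x+1)^e$ at $-1$ is $\pm (b')^r(t^d-1)^e$, where $b' \in F^\times$ is the value of $\phi/y^e$ at $P_*$.
Comparing the two expressions gives \eqref{E:Pow}.
Padding $X$ and $Y$ with zero blocks brings their size to $r^2$.

The coefficients of $\psi$ are polynomials of degree $O(d^3)$.
So in each residue field of $D$, the root $x$ of $\psi$ has pole divisor of degree $O(d^3)$, and then so does $y$.
Use bases consisting of monomials in $x$ and $y$ of bounded degree.
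By Lemma~\ref{L:coordinates}, the entries of $X$ and $Y$ have height $O(d^3)$.
By \eqref{E:Pow}, so does $z$.
\end{proof}

Let $P=p^2$.
Each $u \in K$ is uniquely $\sum_{0 \le i<P} t^i x_i^P$, and its Hasse derivatives of order $j \le 2$ are $D_ju=\sum_i \binom{i}{j}t^{i-j}x_i^P$.
So $D_0,D_1,D_2$ may be used in formulas, and for $u \in F$ the witnesses $x_i$ have height $O(h(u)+1)$.
Let $W(u_1,u_2,u_3)=\det(D_{j-1}u_i)$.
Let $\Rat(x,Q)$ say that there exist $u_1,\ldots,u_4$ such that
\[
	\Pow(u_i,Q) \textup{ for all } i, \qquad u_1+u_2=u_3+u_4, \qquad W(u_1,u_2,u_3) \ne 0, \qquad x=u_2/u_1.
\]

\begin{lemma}[cf.~\cite{BM,Voloch}]
\label{L:Wronskian}
If $\Rat(x,Q)$ holds, then $h(x)=O(Q)$.
\end{lemma}

\begin{proof}
For $z \in C(\Fbar_q)$, let $m_z=\min_i \ord_z u_i$ and $s_z=\sum_i(\ord_z u_i-m_z)$.
Let $H=-\sum m_z$.
Then $h(x) \le H$ and $\sum s_z=4H$.

The nonzero cubic differential $\omega=W(u_1,u_2,u_3)\,dt^3$ may be computed using any local parameter in place of $t$ and, up to sign, using any three of the $u_i$.
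Multiplying all the $u_i$ by a function multiplies $\omega$ by the cube of that function.
Omitting a $u_i$ of order $m_z$, we find that $\ord_z\omega \ge 3m_z+\max(s_z-3,0)$.

Let $\Sigma \subset C(\Fbar_q)$ be the set of zeros and poles of $t(t^d-1)$.
For $z \notin \Sigma$, Lemma~\ref{L:Pow} gives $r \mid s_z$, so $\max(s_z-3,0) \ge \frac78 s_z$.
Summing over all $z$ yields
\[
	6g-6 \ge -3H+\tfrac72H-3\#\Sigma.
\]
Since $\#\Sigma=O(Q)$, we are done.
\end{proof}

The next lemma shows that there are many $x$ satisfying $\Rat$.
It applies the pigeonhole principle to smooth polynomials, as Erd\H{o}s, Stewart, and Tijdeman did to smooth integers \cite{EST}.
Let $s=t+t^{-1}$.

\begin{lemma}
\label{L:pigeonhole}
There is a constant $c$ such that if $Q \ge (n+2)^c$, then every $f \in \F_p[s]$ of degree at most $n$ can be written as
\begin{equation}
\label{E:four}
	f=\frac{x_1-x_2}{x_3-x_4} \qquad\textup{with $x_3 \ne x_4$ and $\Rat(x_i,Q)$ for all $i$,}
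\end{equation}
where the $x_i$ and the witnesses have height $O(Q^3)$.
\end{lemma}

\begin{proof}
Write $Q=p^k$.
For $\zeta \in \mu_d-\{\pm1\}$, we have $\zeta+\zeta^{-1} \in \F_Q$ and
\[
	s+\zeta+\zeta^{-1}=t^{-1}(1+\zeta t)(1+\zeta^{-1}t).
\]
Let $\Pi \in \F_p[s]$ be the product of the distinct linear polynomials so obtained.
It has degree at least $Q/3$, and its irreducible factors have degree at most $k$.
Lemma~\ref{L:Pow}(b) applies to each monic divisor of $\Pi$.

Let $\varepsilon=1/(10P)$, let $\nu=n+20P$, and let $L=k(\nu+1)$.
If $c$ is large, then $k \ge 2$ and $3k\nu \le Q^{\varepsilon/2}$.
Let $V$ be the space of polynomials in $\F_p[s]$ of degree less than $L$.
Let $S \subset V$ be the set of products of $\nu$ distinct monic irreducible factors of $\Pi$.
Then
\[
	\#S \ge \left(\frac{Q}{3k\nu}\right)^{\nu} \ge p^{(1-\varepsilon/2)k\nu} \ge p^{(1-\varepsilon)L}.
\]
By Cauchy--Schwarz, $u_1+u_2=u_3+u_4$ has at least $p^{(3-4\varepsilon)L}$ solutions in $S^4$.

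We next bound the number of solutions with $W=0$.
Elements of $F$ whose orders at $\infty$ represent all classes modulo $P$ span $F$ over $F^P$.
So a proper $F^P$-subspace of $F$ contains at most $p^{L-\lfloor L/P \rfloor}$ elements of $V$.
The operators $D_0,D_1,D_2$ are $F^P$-linear, and they are linearly independent over $F$.
Given $u_1 \ne 0$, the $u_2$ with $u_1D_1u_2=u_2D_1u_1$ therefore form a proper subspace; for any other $u_2$, so do the $u_3$ with $W(u_1,u_2,u_3)=0$.
Thus at most $2p^{3L-\lfloor L/P \rfloor}$ solutions have $W=0$.
Since $L \ge 20P$, this is at most $\frac12 p^{(3-4\varepsilon)L}$.

Hence there is $u_1 \in S$ such that the set $A$ of $u_2$ occurring with it in a solution with $W \ne 0$ satisfies
\[
	\#A \ge \tfrac12 p^{(1-4\varepsilon)L} \ge p^{0.9L-1}.
\]
For $a \in A$, the formula $\Rat(a/u_1,Q)$ holds with witnesses of height $O(Q^3)$.
Since $L \ge 2n+40P$, we have $(\#A)^2>p^{L+n}$.
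So $a+fb=a'+fb'$ for two distinct pairs $(a,b)$ and $(a',b')$ in $A^2$.
Then $b \ne b'$ and $f=(a-a')/(b'-b)$.
Divide all four terms by $u_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:height}]
Multiplying a basis of $\F_q$ over $\F_p$ by $1$ and $t$ gives a basis $(e_i)$ of $\F_q[t,t^{-1}]$ over $\F_p[s]$.
A polynomial in $t$ of degree at most $n$ has coordinates of degree at most $n$.
Let $\Ht(x,Q)$ say that for some admissible $Q_0 \le Q$, we have $x=(\sum f_ie_i)/(\sum f_i'e_i)$, where the denominator is nonzero and each $f_i$ and $f_i'$ has the form \eqref{E:four} with $Q_0$ in place of $Q$.
Then (a) follows from Lemma~\ref{L:Wronskian}.
For (b), take the largest admissible $Q_0 \le Q$, which is at least $Q/r^2$, and apply Lemma~\ref{L:pigeonhole}.
\end{proof}

\section{Defining the polynomials}
\label{S:polynomials}

We now choose $t$.
For a large odd prime $\ell \ne p$, the number of places of $K$ of degree $\ell$ exceeds the class number, so two of them differ by the divisor of a function $t$.
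Then $K/F$ is separable of degree $\ell$, and the place $t=0$ is inert.

\begin{proposition}
\label{P:subfield}
For this $t$, the subfield $F$ is efficiently diophantine in $K$.
\end{proposition}

\begin{proof}
Let $c_3$ be a large power of $p$.
Consider the following condition on $a \in K$: there exist $R$ and $Q=q^k$, with $k \equiv 1 \pmod{2\ell}$ and $Q \ge c_3R$, such that $\Ht(a,R)$ and $\Cong(Q,a^Q-a)$ hold.
Every $a \in \F_q[t]$ satisfies it with witnesses of polynomial height.
We will show that it implies $a \in F$; then $F$ is the set of quotients of such elements.

The Frobenius element $\sigma$ at $t=0$ in the Galois group of the Galois closure of $K/F$ is an $\ell$-cycle, and so is $\sigma^k$.
Moreover, $\sigma^k$ acts on constants as the $Q$th power map.
By the Chebotarev theorem for curves over finite fields, a consequence of the Weil bounds \cite[\S6.4]{FJ}, at least $Q/\ell!-O(\sqrt{Q})$ elements $\alpha \in \F_Q^\times$ are unramified and have Frobenius over $\F_Q$ conjugate to $\sigma^k$.
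For each such $\alpha$, the corresponding place of $F$ is inert in $K$, and the place $w$ above it has odd degree.
By Corollary~\ref{C:Cong}\eqref{I:Cong}, $a$ is regular at $w$, with residue $\bar a \in \F_Q$.
Since $\ell \nmid k$, we get $\bar a \in \F_q(\alpha)$.
So the characteristic polynomial of $a$ over $F$ reduces to $(X-\bar a)^\ell$ at $\alpha$, and its discriminant $\Delta$ vanishes there.
But $h(\Delta)=O(R)$ by Theorem~\ref{T:height}.
If $c_3$ is large enough, this forces $\Delta=0$, so $a$ does not generate $K$ over $F$.
Since $\ell$ is prime, $a \in F$.
\end{proof}

By Proposition~\ref{P:subfield}, a set that is efficiently diophantine over $F$ remains so over $K$.
Until the proof of Theorem~\ref{T:main}, we work over $F$, applying Sections \ref{S:tools} and~\ref{S:heights} with $K=F$.

Let $B=q^3$.
Define the Cartier operators $\lambda_0,\ldots,\lambda_{B-1}$ by $x=\sum t^i\lambda_i(x)^B$.
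The same rule defines them on $\Fbar_q(t)$ and on $\F_q((t))$, and on the latter, $\lambda_i(\sum x_mt^m)=\sum x_{Bm+i}t^m$.
Call $f \in \F_q[t]$ \defi{sparse} if each exponent occurring in $f$ has only the digits $0$ and $1$ in base $B$.
Let $\Pol(f)$ say that there exist $Q>1$ and $b,u \in F$ such that
\[
	b=(1-t^{Q-1})u, \qquad \lambda_0(u)=u, \qquad \lambda_3(b)=0, \qquad \lambda_2(b)=f.
\]

\begin{lemma}
\label{L:sparse}
If $\Pol(f)$ holds, then $f \in \F_q[t]$.
If $f$ is sparse, then $\Pol(f)$ holds with witnesses of height $O(h(f)+1)$.
\end{lemma}

\begin{proof}
If $u$ has a pole of order $m$ at $\alpha \in \Fbar_q$, then $\lambda_0(u)$ has a pole of order at most $\lceil m/B \rceil$ there.
So $\lambda_0(u)=u$ implies that all finite poles of $u$ are simple.
There is none at $0$, since $\lambda_0(1/t)=0$.
The same is then true of $b$.
For $\alpha \ne 0$,
\[
	\frac{1}{t-\alpha}=\sum_{i=0}^{B-1} t^i\,\frac{\alpha^{B-1-i}}{(t-\alpha)^B},
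\]
so a simple pole of $b$ at $\alpha$ would give a pole of $\lambda_3(b)$.
Hence $b$ is a polynomial, and so is $f$.

Now let $f=\sum f_it^i$ be sparse.
Let $Q=B^k$, where $k \ge 1$ is least such that $\deg f<B^{k-1}$.
Let $\rho$ be the cyclic rotation of $k$-digit strings in base $B$; on $\{0,\ldots,Q-2\}$, it is multiplication by $B$ modulo $Q-1$.
Take
\[
	b=\sum_i f_i\sum_{j=0}^{k-1} t^{\rho^j(Bi+2)}.
\]
Each exponent that occurs has no digit $3$ and exactly one digit $2$, which is in the units place only for $j=0$.
So $\lambda_3(b)=0$ and $\lambda_2(b)=f$.
The coefficient $u_m$ of the power series $u=b/(1-t^{Q-1})$ is the coefficient of $b$ indexed by $m \bmod (Q-1)$.
Thus $u_{Bm}=u_m$, which means that $\lambda_0(u)=u$.
\end{proof}

We will twice use the following test on the digits of exponents.

\begin{lemma}
\label{L:rotation}
Let $Q$ be a power of $q$, let $1 \le R \le Q/2$, and let $e \ge 1$.
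Let $f_0,\ldots,f_{e-1} \in \F_q[t]$ satisfy
\begin{equation}
\label{E:rotation}
	\deg f_j<RQ^{e-1} \qquad\textup{and}\qquad f_j \equiv f_0^{Q^j} \pmod{t^{Q^e-1}-1}
\end{equation}
for all $j$.
Then $f_0=U(t,t^Q,\ldots,t^{Q^{e-1}})$ for some $U \in \F_q[x_0,\ldots,x_{e-1}]$ of degree less than $R$ in each variable.
Conversely, every such $U$ arises from a solution to \eqref{E:rotation}.
The variable $x_{e-1-j}$ is absent from $U$ if and only if $\deg f_j<Q^{e-1}$.
\end{lemma}

\begin{proof}
We have $f_0^{Q^j}=f_0(t^{Q^j})$.
Its remainder modulo $t^{Q^e-1}-1$ is obtained from $f_0$ by rotating the $e$ base-$Q$ digits of each exponent $j$ times.
This brings digit number $e-1-j$ into the leading position.
\end{proof}

\begin{theorem}
\label{T:polynomials}
The ring $\F_q[t]$ is efficiently diophantine in $\F_q(t)$.
\end{theorem}

\begin{proof}
Fix an odd integer $e \ge B$ and a power $c_4$ of $p$ with $c_4>c_1+e+1$.
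Consider the following condition on $f$.
There exist $R$, an odd power $Q$ of $q$ with $Q \ge c_4R$, and $f_0,\ldots,f_{e-1}$ such that
\[
	\Ht(f,R), \qquad \Cong(Q,f-f_0), \qquad \Pol(f_j) \textup{ for all } j,
\]
and \eqref{E:rotation} hold.
The $f_j$ are polynomials by Lemma~\ref{L:sparse}, and $Q^e$ is an odd power of $q$, so Corollary~\ref{C:Cong} expresses \eqref{E:rotation} by a formula.

Suppose that $f$ satisfies the condition.
Let $U$ be as in Lemma~\ref{L:rotation}, and let $f^*=U(t,\ldots,t)$.
Then $\deg f^*<eR$ and $f^* \equiv f_0 \pmod{t^{Q-1}-1}$.
So $f-f^*$ has at least $Q-1$ zeros, while its height is at most $(c_1+e)R<Q-1$.
Hence $f=f^* \in \F_q[t]$.

Conversely, let $f=\sum a_it^i$ be a polynomial.
Let $R$ be the least power of $p$ with $R \ge (h(f)+2)^{c_2}$, and let $Q$ be the least odd power of $B$ with $Q \ge c_4R$.
Write each exponent $i$ as $i_0+\cdots+i_{e-1}$, where each $i_j$ has only the digits $0$ and $1$ in base $B$.
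Let $U=\sum a_i x_0^{i_0}\cdots x_{e-1}^{i_{e-1}}$.
The corresponding $f_j$ are sparse, since $Q$ is a power of $B$, and $f_0 \equiv f \pmod{t^{Q-1}-1}$.
So the condition holds with witnesses of height $Q^{O(1)}$, which is polynomial in $h(f)$.
\end{proof}

\section{Simulating Turing machines}
\label{S:machines}

By Theorem~\ref{T:polynomials}, we may now require unknowns to be polynomials, and hence use arbitrary congruences between polynomials.
The \defi{Hadamard product} of $u=\sum u_it^i$ and $v=\sum v_it^i$ is $u \odot v=\sum u_iv_it^i$.

\begin{lemma}
\label{L:Hadamard}
The set of $(u,v,w) \in \F_q[t]^3$ with $w=u \odot v$ is efficiently diophantine.
\end{lemma}

\begin{proof}
We use the familiar description of $u \odot v$ as the diagonal of $u(x)v(y)$.
We have $w=u \odot v$ if and only if there are polynomials $U_1,U_2,U_3$ over $\F_q$, in the variables shown, such that
\begin{equation}
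\label{E:diagonal}
	u(x)v(y)=w(z)+xU_1(x,z)+yU_2(y,z)+(z-xy)U_3(x,y,z).
\end{equation}
Indeed, after setting $z=xy$, the first three terms on the right account for the monomials $x^iy^j$ with $i=j$, $i>j$, and $i<j$, respectively.
If $u$ and $v$ have degree less than $R$, then the $U_i$ may be taken to have degree less than $R$ in each variable.

Let $R$ be a power of $q$ exceeding the degrees of $u,v,w$, and let $Q=qR$.
For $U_i$ bounded as above, both sides of \eqref{E:diagonal} have degree less than $Q$ in each variable.
So \eqref{E:diagonal} is equivalent to its specialization at $(x,y,z)=(t,t^Q,t^{Q^2})$.
There $u(x)$, $v(y)$, $w(z)$ become $u$, $v^Q$, $w^{Q^2}$, and Lemma~\ref{L:rotation} with $e=3$ describes the possible specializations of the $U_i$ by a formula.
For the least $R$, all witnesses have polynomial height.
\end{proof}

\begin{proposition}
\label{P:NP polynomials}
Every subset $A \subset \F_q[t]^n$ in $\NP$ is efficiently diophantine over $\F_q(t)$.
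\end{proposition}

\begin{proof}
We encode the tableau of a verifier, as in \cite{Cook}.
Let $R$ be a power of $q$, and let $a_1,\ldots,a_n,y$ be polynomials of degree less than $R$.
Write their coefficients on parallel tracks of the cells $0,\ldots,R-1$ of a tape, and mark these cells.
There exist an integer $c \ge 1$ and a deterministic one-tape machine, which starts at cell $0$, never moves left of it, and idles after halting, with the following properties.
If it accepts, then $a \in A$.
If $a \in A$ and $R \ge (h(a)+2)^c$, then for some $y$ it accepts within $R^c$ steps.

Encode the content of a cell, including the state if the head is there, as a vector in $\F_q^m$ for a fixed $m$.
We can arrange that a blank cell without the head is $0$, that the last coordinate is nonzero only for the head in the accepting state, and that the initial configuration has generating polynomial
\[
	I=\bigl(a_1,\ldots,a_n,\; y,\; 1+t+\cdots+t^{R-1},\; 1,\; 0,\ldots,0\bigr) \in \F_q[t]^m.
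\]
The next content of a cell is a function $\delta$ of the contents of its left neighbor, itself, and its right neighbor.
Extend $\delta$ to a polynomial map $(\F_q^m)^3 \to \F_q^m$; it has no constant term.
Let $\delta^\odot$ be the map on vectors of polynomials obtained by replacing multiplication by $\odot$.

Let $S=qR^c$ and $T=qS$.
Consider vectors $U=\sum U_it^i \in \F_q[t]^m$ of degree less than $ST$ such that
\begin{equation}
\label{E:tableau}
	U \equiv I+t^{T-1}\,\delta^\odot(t^2U,\,tU,\,U) \pmod{t^{ST}}.
\end{equation}
This expresses each $U_{i+T}$ in terms of $I$ and $U_{i-1},U_i,U_{i+1}$, so it has a unique solution.
Write the first $S$ configurations of the machine as rows of length $T$, and concatenate them.
The result satisfies \eqref{E:tableau}: the ends of adjacent rows do not interact, because the last two cells of each row are $0$ and the head never moves left of cell $0$.
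So the last coordinate of $U$ is nonzero if and only if the machine accepts in fewer than $S$ steps.

Thus $a \in A$ if and only if there exist $R$, $y$, and $U$ as above such that the last coordinate of $U$ is nonzero.
By Corollary~\ref{C:Cong}\eqref{I:degree}, Theorem~\ref{T:polynomials}, and Lemma~\ref{L:Hadamard}, this is a formula whose witnesses have height $R^{O(1)}$.
For $a \in A$, we may take $R \le q(h(a)+2)^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\hfill
\begin{enumerate}[\upshape (a)]
\item
$\Rightarrow$: Guess a solution of polynomial height, and check it.

\noindent $\Leftarrow$:
Take $t$ as in Section~\ref{S:polynomials}, and fix a basis of $K$ over $F$.
Let $A'$ be the set of tuples of polynomials that list numerators and nonzero denominators for the coordinates of an element of $A$.
Then $A'$ is in $\NP$.
By Propositions \ref{P:NP polynomials} and~\ref{P:subfield}, it is efficiently diophantine over $K$.
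By Lemma~\ref{L:coordinates}, each $a \in A$ comes from a tuple in $A'$ of height $O(h(a)+1)$.
So $A$ is efficiently diophantine.

\item
The set of $(a,t^m)$ such that the machine accepts $a$ within $m$ steps is in $\NP$.
Apply (a) to it, and regard the last parameter as an additional unknown.
Every solution has height at least $h(t^m) \ge m \ge \tau(a)$, and taking $m=\tau(a)$ gives the upper bound.
\qedhere
\end{enumerate}
\end{proof}

The proof of Theorem~\ref{T:height} relies on Jacobians of fixed dimension whose Mordell--Weil groups are large enough to account for exponentially many smooth polynomials.
We know of no substitute in characteristic $0$.

\begin{question}
Is $\Z$ efficiently diophantine in $\Q$, with respect to the logarithmic height?
\end{question}

\end{document}
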